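\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Virtual twisted cohomology of hyperbolic three manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a virtual Betti number theorem with twisted coefficients. Let $\rho$ be a strongly irreducible integral representation of a closed hyperbolic three manifold group, all of whose Galois conjugates preserve hermitian forms of nonzero signature. Then the first cohomology with coefficients in $\rho$ has unbounded dimension over the finite covers. We deduce a converse to Raghunathan's vanishing theorem that needs neither arithmeticity nor totally geodesic surfaces, and an application to infinitesimal rigidity.
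\end{abstract}

Let $M$ be a closed orientable hyperbolic three manifold. Denote by $V_n$ the irreducible holomorphic representation of $\SL(2,\C)$ of dimension $n$. A lift of the holonomy turns each $V_m\otimes\overline V_n$ into a local system on $M$. For $m\neq n$ we have
\[
H^1(M';V_m\otimes\overline V_n)=0
\]
on every finite cover $M'$. This is the vanishing theorem of Raghunathan and Borel--Wallach \cite{Ra,BW}. Menal-Ferrer and Porti \cite{MFP} developed its holomorphic case, also for noncompact manifolds, and deduced that the symmetric powers of the holonomy of $M$ are infinitesimally rigid in $\SL(n,\C)$.

Trivial coefficients behave in the opposite way: by Agol's theorem \cite{Ag}, $b_1(M')$ is unbounded. One would like to know which local systems share this behaviour. Largeness of $\pi_1(M)$ cannot decide the question, since it does not distinguish $V_n\otimes\overline V_n$ from $V_n$. We show that a signature forces nonvanishing.

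A representation is \emph{strongly irreducible} if it is irreducible over $\C$ on every subgroup of finite index. A nondegenerate hermitian form of type $(n_+,n_-)$ has \emph{signature} $n_+-n_-$. We write $\overline\Z\subset\C$ for the ring of algebraic integers.

\begin{theorem}\label{thm:main}
Let $M$ be a closed orientable hyperbolic $3$-manifold and let $\rho\colon\pi_1(M)\to\operatorname{GL}(n,\overline\Z)$ be strongly irreducible. Assume that every Galois conjugate of $\rho$ preserves a nondegenerate hermitian form of nonzero signature. Then
\[
\sup_{M'}\ \dim H^1(M';\rho)=\infty,
\]
where $M'$ runs over the finite covers of $M$.
\end{theorem}

For instance, this applies to every strongly irreducible representation over $\Z$ that is self-dual and of odd dimension. For the representations that come from the holonomy, it gives the following.

\begin{theorem}\label{thm:converse}
Assume that $M$ has integral traces and that its invariant trace field $k$ is a quadratic extension of a totally real field. Then, for every odd $n$,
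\[
\sup_{M'}\ \dim H^1(M';V_n\otimes\overline V_n)=\infty.
\]
The same holds for every $n\geq1$ if the invariant quaternion algebra ramifies at all real places of $k$, in particular if $k$ is a CM field. In that case an irreducible finite dimensional representation of the real Lie group $\SL(2,\C)$ has nonzero $H^1$ on some finite cover of $M$ if and only if the vanishing theorem does not exclude it.
\end{theorem}

The cases $n=2$ and $n=3$ are the infinitesimal conformal and projective deformations. For $n\geq 2$, nonvanishing was known from two general constructions. One uses totally geodesic surfaces (Millson \cite{Mi}). The other uses automorphic forms and is confined to arithmetic manifolds (Labesse--Schwermer, Clozel and Rajan \cite{LSch,Cl,Raj}). Beyond them there are particular families and computations, see \cite{Ka,BS,CLT,FGT,Mon}. Theorem~\ref{thm:converse} allows $k$ to have any number of complex places, whereas arithmeticity allows only one.

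The rigidity theorem of \cite{MFP} holds on all finite covers at once. The next result says that this never happens for a Zariski dense representation in $\SL(n,\Z)$.

\begin{theorem}\label{thm:flex}
Let $\rho$ be a Zariski dense representation of $\pi_1(M)$ in $\SL(n,\Z)$, $n\geq2$, or in $\operatorname{Sp}(2n,\Z)$. Then $\dim H^1(M';\operatorname{Ad}\circ\rho)$ is unbounded over the finite covers $M'$ of $M$.
\end{theorem}

These statements are infinitesimal. We do not claim that the classes integrate to deformations.

To prove Theorem~\ref{thm:main} we cut a cover of $M$ along a surface with many components, and glue it back using one matrix for each component. The twisted cohomology is nonzero exactly on a hypersurface in the space of matrices, and we must find a point of this hypersurface made of permutation matrices. The signature provides unitary points and integrality provides $p$-adic ones. A local--global principle then gives the required point, provided that the hypersurface is irreducible. Irreducibility comes from the dynamics of a pseudo-Anosov flow.

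The local--global principle is inspired by the proof of Smyth's conjecture by Ellenberg and Hardt \cite{EH}. They treat scalar linear combinations of permutation matrices over $\Q$, and they point out the analogy with the homology of finite covers. The use of finite covers to simplify the boundary of a fibered cone follows an idea of Liu \cite{Liu}. Throughout we use Agol's theorems \cite{Ag} that $M$ is virtually fibered and that $\pi_1(M)$ is large and subgroup separable.

Section~\ref{sec:lg} contains the local--global principle. In Section~\ref{sec:surf} we construct the surface, and in Section~\ref{sec:simple} we prove irreducibility. The unitary points are found in Section~\ref{sec:sf}, which ends with the proof of Theorem~\ref{thm:main}. Theorems~\ref{thm:converse} and~\ref{thm:flex} are deduced in Section~\ref{sec:appl}. Appendix~\ref{app} proves a lemma on lattices used in Section~\ref{sec:lg}.

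\section{A local--global principle for permutation matrices}\label{sec:lg}

\begin{definition}
A \emph{coloured automorphism} is an automorphism $T$ of a nonzero finite dimensional vector space $U$, together with a decomposition $U=U_1\oplus\dots\oplus U_r$, which $T$ need not preserve. Let $p_i$ be the projections. We call $T$ \emph{simple} if the operators $p_iT$ generate the algebra $\End(U)$.
\end{definition}

The algebra generated by the $p_iT$ contains $T$, hence $T^{-1}$ and the $p_i$. It is spanned by the operators
\[
A_w=p_{i_n}T\cdots p_{i_1}Tp_{i_0},\qquad w=(i_0,\dots,i_n).
\]
For a tuple $X=(X_1,\dots,X_r)$ of $n\times n$ matrices put
\[
L(X)=1-\sum_i p_iT\otimes X_i,\qquad Z_n=\{X\mid\det L(X)=0\}.
\]

\begin{theorem}[Helton--Klep--Vol\v{c}i\v{c} {\cite[\S3]{HKV}}]\label{thm:HKV}
Over an algebraically closed field of characteristic zero, if $T$ is simple then $\det L(X)$ is an irreducible polynomial for all large $n$. Two nonisomorphic simple coloured automorphisms have different hypersurfaces $Z_n$ for all large $n$.
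\end{theorem}

\begin{theorem}\label{thm:lg}
Let $T$ be a simple coloured automorphism over $\overline\Q$. Assume that:
\begin{itemize}
\item[(a)] for every embedding $\overline\Q\to\C$ and all large $n$, the set $Z_n\cap\Un(n)^r$ has real codimension one in $\Un(n)^r$;
\item[(b)] for every nonarchimedean place of $\overline\Q$, some eigenvalue of $T$ has absolute value $1$.
\end{itemize}
Then some $Z_n$ contains a tuple of permutation matrices.
\end{theorem}

For $r=1$ this is Kronecker's theorem on roots of unity. Salem numbers show that simplicity cannot be omitted.

\begin{proof}
Fix a place, and let $F$ be $\C$ or the valued field $\overline\Q$ accordingly. Call $X$ \emph{isometric} if the $X_i$ are unitary, respectively invertible over the valuation ring. For large $n$, the isometric points are Zariski dense in the irreducible hypersurface $Z_n$. Over $\C$ this follows from (a), because a subvariety of codimension two meets the real form $\Un(n)^r$ in real codimension at least two. At a finite place the isometric points are open in $Z_n$ for the valuation topology, and (b) provides a scalar one. A nonempty open subset of an irreducible variety over an algebraically closed valued field is Zariski dense.

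Regard $\xi\in\ker L(X)$ as a linear map $F^n\to U$. It satisfies
\begin{equation}\label{eq:xi}
p_i\xi=p_iT\xi X_i^{\mathsf t}\qquad(i=1,\dots,r).
\end{equation}
We claim that the images of these maps, for $X$ isometric, span $U$. Otherwise they are killed by some $0\neq\lambda\in U^*$. On $Z_n$ the columns of the adjugate of $L(X)$ lie in $\ker L(X)$. So $(\lambda\otimes1)\operatorname{adj}L(X)$ vanishes on $Z_n$, and is divisible by $\det L(X)$. Hence $(\lambda\otimes1)L(X)^{-1}$ is a polynomial in $X$. Taking all $X_i$ equal to a scalar $z$, we find that $\sum_k z^k\lambda T^k$ is a polynomial. This is absurd, as $T$ is invertible.

Taking a direct sum, we obtain an isometric $X$ and a surjective $\xi$ satisfying \eqref{eq:xi}. The image $B$ of the unit ball under $\xi$ is an ellipsoid, respectively a lattice, and $p_iB=p_iTB$ for all $i$.

Let $K$ be a number field of definition. At all but finitely many places of $K$, the lattice spanned by a fixed basis is preserved by $T$ and has the same property. The lattices found above the remaining finite places are defined over a totally imaginary finite Galois extension $K'/K$. Their conjugates give lattices at all places of $K'$ above these. Together they define an $\mathcal O_{K'}$-lattice $\Lambda\subset U_{K'}$ with $p_i\Lambda=p_iT\Lambda$. The orthogonal sum of the archimedean norms is a euclidean norm on $U_{K'}\otimes_\Q\R$ for which $p_i$ and $p_iT$ induce the same quotient norm.

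If some eigenvalue of $T$ is a root of unity, take all $X_i$ equal to a suitable cyclic permutation. Otherwise Lemma~\ref{lem:round} gives $w_1,\dots,w_n\in\Lambda$, not all zero, such that for each $i$ the lists $(p_iw_k)_k$ and $(p_iTw_k)_k$ differ by a permutation. This is a nonzero solution of \eqref{eq:xi} with permutation matrices $X_i$.
\end{proof}

\section{Surfaces transverse to the suspension flow}\label{sec:surf}

In this section and the next, $M$ is fibered, $\Gamma=\pi_1(M)$, and $\phi\colon\Gamma\to\Z$ is the class of the fibration. We use the suspension flow of the pseudo-Anosov monodromy, and keep the name $\phi$ on finite covers. The universal cover is $\widetilde M=\mathcal O\times\R$, where $\mathcal O$ is the plane of orbits. The flow increases the \emph{height} $h\in\R$ at unit speed, and $h(gx)=h(x)+\phi(g)$. As $h$ is Lipschitz, the orbits are uniform quasigeodesics.

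\subsection{Missing a single orbit}

\begin{proposition}\label{prop:surface}
Let $\gamma_0$ be a nonsingular closed orbit. Some finite cover of $M$ contains a closed orbit $\gamma$ covering $\gamma_0$, and a closed surface $S$ transverse to the flow, with connected complement, that misses $\gamma$ and meets every other closed orbit.
\end{proposition}

\begin{proof}
Let $o_0$ be a lift of $\gamma_0$, translated forwards by $\gamma\in\Gamma$. By \cite{KM,BWi} there is a quasifuchsian closed surface subgroup $\Sigma_0$ whose limit circle separates the ends of $o_0$. Let $\Pi\subset\widetilde M$ be a plane on which $\Sigma_0$ acts cocompactly, preserving its sides. Replacing $\Sigma_0$ by a subgroup of finite index and $\gamma$ by a power, we may assume $\langle\Sigma_0,\gamma\rangle=\Sigma_0*\langle\gamma\rangle$, by \cite{Gi}. Put $\tau=\phi(\gamma)$. The projection of $\Pi$ to the axis of $\gamma$ is bounded. Hence there is $C$ such that every orbit segment joining $\Pi$ and $\gamma^n\Pi$ lasts at least $|n|\tau-C$. Put $R=\tau+C+1$.

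We choose subgroups of finite index $\Sigma\subset\Sigma_0$ and $\Gamma'\subset\Gamma$, with $\langle\Sigma,\gamma\rangle\subset\Gamma'$, so that:
\begin{enumerate}
\item if $g\in\Gamma'$ and an orbit joins $\Pi$ and $g\Pi$ in time at most $R$, then $g\in\Sigma\gamma^n\Sigma$ for some $n$;
\item the set $K$ of points of $\Pi$ joined in time at most $R$ to some $\gamma^n\Pi$, $n\neq0$, is disjoint from its other $\Sigma$-translates.
\end{enumerate}
The set $K$ is bounded, since finitely many $n$ occur and $\Sigma_0\cap\gamma^n\Sigma_0\gamma^{-n}=1$. So (2) holds once $\Sigma$ avoids a finite set. The elements of $\Gamma$ that satisfy the hypothesis of (1) form finitely many double cosets of $\Sigma_0$. For those in $\Sigma_0*\langle\gamma\rangle$, keep the interior $\Sigma_0$-syllables of their normal forms out of $\Sigma$. Then (1) holds for $g\in\langle\Sigma,\gamma\rangle$, and separability of this subgroup gives $\Gamma'$.

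Let $\phi'\colon\Gamma'\to\Z$ be dual to the immersed surface $\Sigma\backslash\Pi$. Call the sets $\{g\gamma^n\Pi\}_{n\in\Z}$, $g\in\Gamma'$, \emph{families}. By the free product structure, two distinct planes belong to at most one common family, and the stabilizer of a family is $g\langle\gamma\rangle g^{-1}$.

Let $\delta\in\Gamma'$ translate an orbit $o$ forwards. Consider the $\Gamma'$-translates of $\Pi$ whose limit circles separate the ends of $o$. If there are $N$ of them modulo $\delta$, then $|\phi'(\delta)|\leq N$. Choose $\delta$-equivariantly a crossing point on each one, order them by height, and break the list into runs at the gaps longer than $R$. By (1) and (2), each run lies in a single family. So a run of $j$ planes lasts at least $(j-1)\tau-C$, and together with the next gap it lasts more than $j\tau$. Therefore $\phi(\delta)>N\tau$, unless there is just one infinite run. In that case $\delta$ preserves a family, so it is conjugate to a power of $\gamma$. For $\delta=\gamma$ the strict inequality fails. Hence only the planes $\gamma^n\Pi$ occur, and $\phi'(\gamma)=1$ for a suitable coorientation.

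Thus $\phi-\tau\phi'$ vanishes on $\gamma$ and is positive on all other closed orbits of $\Gamma'\backslash\widetilde M$. Mosher's transverse surface theorem \cite{Mo} says that an integral class which is nonnegative on closed orbits is dual to a surface transverse to the flow, after dynamically blowing up the singular orbits on which it vanishes. Here there are none, and we get a transverse surface $S$.

The orbits that never meet $S$ form a locally maximal hyperbolic set whose only closed orbit is $\gamma$. By the closing lemma its chain recurrent part is $\gamma$. A homoclinic orbit would be chain recurrent, so the whole set is $\gamma$. The complementary components of $S$ that do not contain $\gamma$ are therefore products. We remove them by deleting parallel components of $S$.
\end{proof}

Until the end of Section~\ref{sec:simple} we replace $M$ by this cover, and write $\psi$ for the class dual to $S$. The components of $S$ are incompressible, being transverse to the flow. They are not fibers, because $\psi$ lies on the boundary of a fibered cone \cite{Fr}. Hence they are quasifuchsian (cf.\ \cite{CLR}).

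\subsection{The return map in homology}

Let $N$ be $M$ cut along $S$, with the flow entering through $S_-$ and leaving through $S_+$. The only orbit that stays in $N$ is the hyperbolic orbit $\gamma$, so $N$ is a cobordism with a single round handle. It retracts to the union of $S_+$ and the unstable annulus or M\"obius band of $\gamma$, and similarly for $S_-$. Thus, over $\Z\Gamma$, the chain complex of each pair $(N,S_+)$, $(N,S_-)$ is homotopy equivalent to
\begin{equation}\label{eq:handle}
\Z\Gamma\xrightarrow{\ 1\pm\gamma\ }\Z\Gamma .
\end{equation}

Let $M_1\to M$ be a finite cover, and let $S_1$, $N_1$ be the preimages of $S$, $N$. We call the components of $S_1$ \emph{colours}, and number them $1,\dots,r$. A representation $W$ of $\pi_1(M_1)$ is \emph{admissible} if $1-g^2$ is invertible on $W$ for each component $g$ of the preimage of $\gamma$. In that case both inclusions $S_1\to N_1$ induce isomorphisms in homology, by \eqref{eq:handle}. Following the flow through $N_1$, we get an automorphism
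\[
T\colon U\to U,\qquad U=H_1(S_1;W),
\]
coloured by the components of $S_1$. Every component of $N_1$ contains a lift of $\gamma$, so $H_0(S_1;W)\cong H_0(N_1;W)=0$. By duality $H_2(S_1;W)=0$, and so $\dim U=-\chi(S_1)\dim W>0$.

Given invertible matrices $X=(X_1,\dots,X_r)$, let $\pi_X$ be the local system that is trivial on $N_1$ and is glued by $X_i$ across the $i$-th colour. The Mayer--Vietoris sequence and Poincar\'e duality give:

\begin{lemma}\label{lem:MV}
If $W$ is admissible, then $H^1(M_1;W\otimes\pi_X)\cong\ker L(X)$, and $W\otimes\pi_X$ is acyclic if and only if $L(X)$ is invertible.
\end{lemma}

When all the $X_i$ equal a scalar $z$, we write $z^\psi$ for $\pi_X$. Similarly, $t^\phi$ denotes the character $g\mapsto t^{\phi(g)}$. For any $W$, the representation $W\otimes t^\phi$ is admissible for all but finitely many $t$.

\section{The simplicity theorem}\label{sec:simple}

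\begin{definition}
A finite regular cover $M_1\to M$ is \emph{resolving} if the following holds. Given finitely many pairwise nonisomorphic irreducible complex representations $W_j$ of $\pi_1(M_1)$, the coloured automorphisms of the $W_j\otimes t^\phi$ are simple and pairwise nonisomorphic for all but finitely many $t\in\C^*$.
\end{definition}

\begin{theorem}\label{thm:simple}
Every finite cover of $M$ is covered by a resolving cover.
\end{theorem}

We expand the coefficients of $A_w$ as series in $t$ that count orbit segments, as in Novikov theory. Then we look for a word $w$ whose leading term cannot cancel. The letter $C$ denotes various constants. \emph{They never depend on the cover or on the representation.}

\subsection{Walls and boxes}

A \emph{wall} is a component of the preimage of $S$ in $\widetilde M$. Walls are uniformly quasiconvex and lie at a definite distance from one another. Each wall separates $\widetilde M$, and an orbit crosses it at most once. The walls crossed between two given ones are those that separate them. The piece of an orbit between two consecutive walls is a \emph{step}. The colours of $M_1$ are the $\pi_1(M_1)$-orbits of walls.

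At each height $h$ the plane $\mathcal O$ has a singular flat structure. Let $d_h^s$ and $d_h^u$ be the total displacements in the stable and unstable directions along flat geodesics, and put $d_h=d^s_h+d^u_h$. As $h$ increases, $d^s_h$ decays and $d^u_h$ grows exponentially.

A \emph{box} at height $h$ is a disc in $\mathcal O$ of $d_h$-diameter at most $1$, bounded by nonsingular segments that are alternately stable and unstable. We only use small squares, and regular polygons centred at singular points. Since the fiber is compact, we can fix $\varepsilon>0$ and a $\Gamma$-invariant family of boxes at integer heights, finite modulo $\Gamma$, such that:
\begin{itemize}
\item[--] for each $h\in\Z$, every point of $\mathcal O$ lies in a box at height $h$, at $d^s_h$-distance more than $2\varepsilon$ from its unstable sides and at $d^u_h$-distance more than $2\varepsilon$ from its stable sides;
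\item[--] if an orbit $o$ crosses a wall at height $h\in\R$ and $d_h(o,o')\leq\varepsilon$, then $o'$ crosses this wall at a height within $1$ of $h$.
\end{itemize}

\begin{lemma}\label{lem:travel}
There is $D$ with the following property. Let $o,o'$ be orbits crossing a wall $a$, and let $x\in o$ be a point after $a$, of height $h$, at distance at least $D$ from $a$.
\begin{itemize}
\item[(i)] If $d_h(o,o')\leq1$, then $d_h^s(o,o')\leq\varepsilon$.
\item[(ii)] If both orbits cross a wall $b$ that comes after $x$ and is at distance at least $D$ from $x$, then $d_h(o,o')\leq\varepsilon$.
\end{itemize}
The analogue of (i) holds for the reversed flow.
\end{lemma}

\begin{proof}
Quasigeodesic quadrilaterals are thin and walls are quasiconvex. So in case (i) the points of $o$ with heights in $[h-s,h]$ are within a fixed distance of $o'$, where $s\to\infty$ as $D\to\infty$. The height is Lipschitz and its level planes are uniformly properly embedded. Hence $d_{h-s}(o,o')\leq C$, with $C$ independent of $D$, and $d^s_h(o,o')$ is exponentially small in $s$. In case (ii) the same argument applies on $[h-s,h+s]$.
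\end{proof}

Let $D_0$ bound the distance in $\widetilde M$ from $(o,h)$ to $(o',h')$ whenever $d_h(o,o')\leq1$ and $|h-h'|\leq1$. Fix $m$ so that walls $m$ or more steps apart are at distance at least $D+D_0$. By (ii):
\begin{equation}\label{eq:sync}
\begin{minipage}{0.8\textwidth}
two orbits that cross the same consecutive walls $e_0,\dots,e_n$ cross $e_k$ at heights within $1$ of each other, for $m\leq k\leq n-m$.
\end{minipage}
\end{equation}
Moreover, if $n\geq2m$, such a sequence of walls has trivial stabilizer. Indeed, by (ii) the stabilizer moves a crossing point with $e_m$ within a bounded set, and $\Gamma$ is torsion-free.

We also need an elementary fact about intersection numbers. Let $c,c'$ be $1$-chains in $\mathcal O$ with no boundary in a box or rectangle $B$. Assume that $c$ misses the unstable sides of $B$ and $c'$ misses the stable sides. Then their intersection number in $B$ depends only on their relative homology classes in $B$. So it is an integral bilinear expression in the numbers $c\cdot J$ and $c'\cdot J'$, where $J$ runs over the stable sides and $J'$ over the unstable ones. For a rectangle it equals
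\begin{equation}\label{eq:planar}
\pm(c\cdot J)(c'\cdot J').
\end{equation}

\subsection{Counting orbit segments}

Let $\Gamma_1=\pi_1(M_1)$ and let $W$ be a complex representation of $\Gamma_1$. We extend scalars to the algebraically closed field of Puiseux series in $t$. Each computation takes place in some $\C((t^{1/k}))$, with valuation $v$.

We view a chain with coefficients in $W\otimes t^{-\phi}$ as an equivariant chain $\sum c_\sigma\sigma$ on $\widetilde M$, made of simplices of bounded size. Its \emph{valuation} is the minimum of $v(c_\sigma)+h(\sigma)$, where $h(\sigma)$ is the integer part of the height of the first vertex. For the dual coefficients $W^*\otimes t^\phi$ we use $v(c_\sigma)-h(\sigma)$. Classes in $U$ are represented on a fixed triangulation of $S$, and classes in $U^*$ on the dual cell decomposition. We take their edges to project to broken lines in $\mathcal O$, in general position with respect to each other and to the countably many rectangles and boxes used below. The valuation of a class is the largest valuation of a cycle representing it.

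Two estimates hold uniformly in $\Gamma_1$ and $W$. First, $T$ and $T^{-1}$ change valuations by at most $C$. This is because the equivalences with \eqref{eq:handle} are given by fixed matrices over $\Z\Gamma$, while $1\pm\gamma$ is inverted by a geometric series. Second, for $0\neq y\in U$ there is $y'\in U^*$ with $v(y')\geq0$ and $v\langle y',y\rangle\leq v(y)+C$. This follows from the duality between the two cellular complexes.

Let $y$ be a cycle and $y'$ a dual cycle. For walls $a,b$, with $b$ after $a$, let $I(a,b)$ be the intersection number in $\mathcal O$ of the part of $y$ on $a$ with the part of $y'$ on $b$. It is a sum over orbit segments from $a$ to $b$. A segment of duration $s$ contributes a term of valuation at least
\begin{equation}\label{eq:duration}
v(y)+v(y')+s-C,
\end{equation}
so the sum converges. If $w$ has at least $2m$ steps, then
\begin{equation}\label{eq:count}
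\langle y',A_wy\rangle=\sum I(a,b).
\end{equation}
The sum runs over the $\Gamma_1$-orbits of pairs $(a,b)$ joined by an orbit segment whose sequence of colours is $w$.

To see this, note that the first return map of $S$ is defined away from the circles where the stable annulus or M\"obius band of $\gamma$ meets $S_-$. Near them the return time tends to infinity. Flowing for time $s$ raises valuations by $s+O(1)$. So, after subdivision, the image of $y$ under the return map is a convergent series of simplices, and the flow sweeps out a convergent homology in $N_1$ between $y$ and its image. By simplicial approximation, convergent series compute the usual homology. Thus the image represents $Ty$. We iterate, restrict to the prescribed colours, and intersect with $y'$. Since the pairs $(a,b)$ have trivial stabilizers, this gives \eqref{eq:count}.

\begin{definition}
An \emph{exit} of a wall $a$ is a nonsingular rectangle $Q\subset\mathcal O$ with a height $h$ such that $Q\times\{h\}$ lies after $a$, at distance at least $D$, and every orbit in $Q$ that crosses $a$ is at $d^s_h$-distance more than $\varepsilon$ from the unstable sides of $Q$. The \emph{flux} $F$ of $y$ through $Q$ is the intersection number of the part of $y$ on $a$ with a stable side of $Q$. Its \emph{order} is $v(F)+h$.

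Reversing the flow, we define an \emph{entrance} $Q'$ of a wall, the flux $F'$ of a dual cycle through $Q'$, and its order $v(F')-h$.
\end{definition}

The flux is a convergent sum, of order at least $v(y)-C$. It can be computed on any stable segment that crosses $Q$.

\begin{lemma}\label{lem:flux}
There is a $\Gamma$-invariant family of pairs (wall, exit), finite modulo $\Gamma$ and independent of $\Gamma_1$ and $W$, with the following property. If a cycle $y$ and its class both have valuation $0$, then the flux of $y$ through some exit of the family has order at most $C$. The same holds for dual cycles and entrances.
\end{lemma}

\begin{proof}
By the two uniform estimates there is a dual cycle $y'$ with $v(y')\geq0$ and $v\langle y',T^{2m}y\rangle\leq C$. By \eqref{eq:count}, $v(I(a,b))\leq C$ for some walls $a,b$ that are $2m$ steps apart. By \eqref{eq:duration}, some orbit $o$ goes from $a$ to $b$ in time at most $C$.

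Take an integer $h$ within $1$ of the height at which $o$ crosses the middle wall. Let $B$ be a box at height $h$ containing $o$, with the margins $2\varepsilon$ required above. By Lemma~\ref{lem:travel}(ii), all orbits from $a$ to $b$ lie in $B$. By (i), the orbits in $B$ that cross $a$ are at $d_h^s$-distance more than $\varepsilon$ from the unstable sides. Symmetrically, those that cross $b$ avoid the stable sides. Hence $I(a,b)$ is an integral combination of pairings $\langle y'\cdot J',y\cdot J\rangle$.

Each $y'\cdot J'$ has order at least $-C$, so some $y\cdot J$ has order at most $C$. A thin rectangle in $B$ along $J$ is the required exit. As $B\times\{h\}$ is at bounded distance from $a$, finitely many pairs occur modulo $\Gamma$. The proof for entrances is symmetric.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:simple}}

\emph{Step 1: chains of rectangles.} Say that a rectangle $Q_2$ \emph{follows} $Q_1$ if $Q_1\cap Q_2$ is a rectangle whose unstable sides lie in those of $Q_1$ and whose stable sides lie in those of $Q_2$. If $Q_3$ also follows $Q_2$, then $Q_3$ follows $Q_1$ and $Q_1\cap Q_3\subset Q_2$.

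Fix a nonsingular periodic point $z\in\mathcal O$ whose orbit crosses a wall $e$. Let $\delta$ generate its stabilizer, with $\phi(\delta)>0$. Let $Q_0$ be a rectangle centred at $z$, so small that all its orbits cross $e$. Then $\delta Q_0$ follows $Q_0$. If the unstable leaf of $z$ meets the stable leaf of $gz$, then $\delta^kg\delta^kQ_0$ follows $Q_0$ for large $k$.

These elements $g$ generate $\Gamma$. Indeed, label each leaf through a point of $\Gamma z$ by the corresponding coset of the subgroup that they generate. Leaves that cross have the same label, and these leaves are dense in both foliations. So the label is locally constant on the connected set of nonsingular points.

We can therefore fix a finite generating set $\mathcal G$ of $\Gamma$ such that $\phi(g)>0$ and $gQ_0$ follows $Q_0$ for all $g\in\mathcal G$. By density again, we choose equivariantly an element $g_Q$ for each exit $Q$ of Lemma~\ref{lem:flux} so that $g_QQ_0$ follows $Q$. Likewise we choose $g_{Q'}$ for each entrance so that $Q'$ follows $g_{Q'}Q_0$.

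\medskip
\emph{Step 2: the cover.} Let $R$ be a large constant, to be fixed in Step 4. We choose a normal subgroup $\Gamma_1$ of finite index, inside any given one, such that:
\begin{enumerate}
\item two orbit segments of $2m+1$ steps, each step lasting at most $R$, that have the same colours cross $\Gamma$-equivalent sequences of walls;
\item $\Gamma/\Gamma_1$ acts faithfully on the colours of the walls in $\Gamma e$.
\end{enumerate}
The $\Gamma$-orbits of pairs of walls correspond to double cosets of wall stabilizers, and only finitely many occur in (1). They are separable by \cite{Min,Ag}. So (1) holds for all $\Gamma_1$ contained in some normal subgroup $\Gamma_0$ of finite index.

For (2), let $\Sigma$ be the stabilizer of $e$. It is quasiconvex of infinite index, so $\langle\Sigma,g\rangle=\Sigma*\langle g\rangle$ for some $g\neq1$, by \cite{Ar}. By subgroup separability, the closure of this free product in $\widehat\Gamma$ is its profinite completion. Its finite quotients $(\Sigma/\Sigma')\wr\Z/2$ show that the closures of $\Sigma$ and $g\Sigma g^{-1}$ meet trivially. By compactness, some subgroup $K\supset\Sigma$ of finite index satisfies $K\cap gKg^{-1}\subset\Gamma_0$. We take for $\Gamma_1$ the normal core of $K$.

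Let $W=\bigoplus W_j$, with the $W_j$ irreducible and pairwise nonisomorphic. Write $y=(y_j)\in U$ and $y'=(y'_j)\in U^*$. We shall prove:
\begin{equation}\label{eq:claim}
\text{if $y_j\neq0$ and $y'_j\neq0$ for some $j$, then $\langle y',A_wy\rangle\neq0$ for some $w$.}
\end{equation}
With one summand, \eqref{eq:claim} excludes proper invariant subspaces. With two, it excludes the graph of an isomorphism. By Burnside's theorem the $A_w$ then span the product of the endomorphism algebras of the summands. This is the nonvanishing of a rational function of $t$, so it persists for all but finitely many $t\in\C^*$. Thus \eqref{eq:claim} implies the theorem.

\medskip
\emph{Step 3: a large term.} Discard the indices for which $y_j$ or $y'_j$ is zero. Multiplying $y_j$ and $y_j'$ by inverse scalars does not change the pairings. After an overall rescaling, we may thus assume $v(y_j)=v(y'_j)\geq0$, with equality for $j=1$. Choose cycles realizing these valuations.

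Apply Lemma~\ref{lem:flux} to $y_1$ and $y'_1$. We get an exit $Q$ of a wall $a$ and an entrance $Q'$ of a wall $b$. Let $F=(F_j)$ and $F'=(F'_j)$ be the fluxes of $y$ and $y'$ through them, and put $\mu=\min_j(v(F_j)+v(F_j'))$. The coefficient of $t^{\mu+\phi(g)}$ in $\langle gF',F\rangle$ is a matrix coefficient $f(g)$ of the complex representation $W^*$. It is not identically zero on $\Gamma_1$, by our hypothesis on the $W_j$.

Consider the elements
\[
g=g_Q\,u_0u_1\,g_{Q'}^{-1}.
\]
Here $u_0$ is a fixed long positive word in $\mathcal G$, whose prefixes visit every coset of $\Gamma_1$ many times, and such that $g_Qu_0g_{Q'}^{-1}\in\Gamma_1$. The word $u_1$ runs over the positive words that lie in $\Gamma_1$. These form a semigroup that generates $\Gamma_1$ as a group, because the directed Cayley graph of $\Gamma/\Gamma_1$ is strongly connected. In any finite dimensional representation of $\Gamma_1$, the span of this semigroup is an algebra, so it contains inverses and equals the span of $\Gamma_1$. Hence we can choose $u_1$ with $f(g)\neq0$.

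Let $h,h'$ be the heights of $Q,gQ'$. By the choice of $Q$ and $Q'$,
\begin{equation}\label{eq:large}
v\langle gF',F\rangle\leq h'-h+C.
\end{equation}
Write $u_0u_1=g_1\cdots g_l$. Each rectangle in the list
\[
Q,\quad g_QQ_0,\quad g_Qg_1Q_0,\quad\dots,\quad g_Qg_1\cdots g_lQ_0,\quad gQ'
\]
follows the previous one. So the rectangle $B=Q\cap gQ'$ is contained in all of them. By \eqref{eq:planar}, the orbits in $B$ contribute $\pm\langle gF',F\rangle$ to $I(a,gb)$. By \eqref{eq:duration} and \eqref{eq:large}, one of them contains a segment $o$ from $a$ to $gb$ whose duration $|o|$ satisfies
\[
h'-h\leq|o|\leq h'-h+C.
\]
This orbit crosses each wall $g_Qg_1\cdots g_ke$ at a height within $C$ of $h+\phi(g_1\cdots g_k)$. Therefore every step of $o$ lasts at most $C$, and $o$ meets all the colours of walls in $\Gamma e$.

Since $u_0$ is long, Lemma~\ref{lem:travel}(ii) applies to $o$ at both heights $h$ and $h'$. So any other orbit $o'$ from $a$ to $gb$ satisfies $d^s_h(o,o')\leq\varepsilon$ and $d^u_{h'}(o,o')\leq\varepsilon$. By the definition of exits and entrances, the flat geodesic from $o$ to $o'$ cannot reach a side of $B$. Thus $o'\in B$, and we conclude that
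\[
I(a,gb)=\pm\langle gF',F\rangle,\qquad v(I(a,gb))\leq|o|+C.
\]

\medskip
\emph{Step 4: there is no cancellation.} Let $w$ be the sequence of colours of $o$. By \eqref{eq:duration} and \eqref{eq:count}, it is enough to prove the following, for a suitable constant $C_1$. Every segment $o'$ with colours $w$ and $|o'|\leq|o|+C_1$ crosses a $\Gamma_1$-translate of the sequence of walls of $o$. We enlarge $C_1$ so that it also bounds the duration of the steps of $o$.

Put $C_2=(2m+1)C_1+2$, and fix $R>2C_1+2C_2$. This is not circular, as $C_1$ does not depend on $\Gamma_1$. Suppose that $k$ steps of $o'$ last more than $R$. They cut $o'$ into $k+1$ stretches, some possibly empty.

Consider a stretch of at least $2m+1$ steps. By (1), the walls of any $2m+1$ consecutive steps are carried to the corresponding walls of $o$ by an element of $\Gamma$. Successive elements are equal, because a sequence of $2m$ steps has trivial stabilizer. So one element works for the whole stretch. By \eqref{eq:sync}, the stretch is shorter than the corresponding part of $o$ by at most $C_2$. This last assertion is obvious for stretches with fewer steps. Hence
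\[
C_1\geq|o'|-|o|\geq k(R-C_1)-(k+1)C_2,
\]
which forces $k=0$. So a single element of $\Gamma$ carries the walls of $o'$ to those of $o$. It fixes all the colours in $w$, hence it lies in $\Gamma_1$ by (2). This proves \eqref{eq:claim} and the theorem.\qed

\section{Spectral flow and finite covers}\label{sec:sf}

\subsection{The twisted signature operator}

Let $V$ be a local system on a closed oriented Riemannian $3$-manifold, with a parallel nondegenerate hermitian form of type $(n_+,n_-)$. Choose an orthogonal splitting of bundles $V_+\oplus V_-$ into definite parts. Let $\star$ be the Hodge star multiplied by $\pm1$ on $V_\pm$. For a unitary representation $\pi$, consider the odd signature operator of Lusztig and Atiyah--Patodi--Singer \cite{APS}, on $0$-forms and $2$-forms with values in $V\otimes\pi$:
\[
B_\pi(f,\omega)=(-\star d\omega,\ \star df+d\star\omega).
\]
It is elliptic and self-adjoint, with kernel $H^0\oplus H^2$. By duality it is invertible exactly when $V\otimes\pi$ is acyclic. In that case we call $\pi$ \emph{acyclic}.

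A family of unitary representations \emph{has spectral flow} if the spectral flow of $B_\pi$ is nonzero along some path in the family with acyclic ends. Spectral flow is invariant under homotopy, additive under direct sums, and unchanged by induction from a finite cover. It vanishes on paths of acyclic representations. Perturbing and subdividing a path gives:

\begin{lemma}\label{lem:local}
Assume that a real analytic manifold of representations, with dense acyclic locus, has spectral flow. Then outside any closed analytic subset of codimension at least two there is a point all of whose neighbourhoods have spectral flow.
\end{lemma}

If $M$ is fibered, the Wang sequence shows that $\chi t^\phi$ is acyclic for all but finitely many $t$. So acyclic characters are dense in $\mathbf T(M)=\Hom(\pi_1(M),\Un(1))$.

\begin{proposition}\label{prop:sf}
Let $M$ be a fibered closed hyperbolic $3$-manifold, and assume $n_+\neq n_-$. Then, for some finite cover $M'$, some component of $\mathbf T(M')$ has spectral flow.
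\end{proposition}

\begin{proof}
Suppose not. For $\kappa\in H^1(M;\Z)$, the spectral flow of the loop $z^\kappa$ is an index on $M\times S^1$. By the index theorem it is a fixed nonzero multiple of $\langle\kappa\cup(c_1(V_+)-c_1(V_-)),[M]\rangle$. So this difference of Chern classes is torsion. So is their sum, because $V$ is flat. Passing to a finite cover, we may assume that $c_1(V_\pm)=0$, so that the bundles $V_\pm$ are trivial. Up to a term of order zero, $B_\chi$ is then the sum of $n_+$ copies of $B^0_\chi$ and $n_-$ copies of $-B^0_\chi$, where $B^0$ is the operator for trivial $V$.

Let $\eta(\chi)$ and $\eta^0(\chi)$ be the eta invariants of $B_\chi$ and $B^0_\chi$. We use three facts from \cite{APS}.
\begin{itemize}
\item[--] Along a path of operators, the eta invariant varies by the integral of a local density, plus integer jumps. Between invertible operators, the jumps add up to twice the spectral flow.
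\item[--] Modulo $\Z$, the function $\eta^0$ is locally constant.
\item[--] Let $q$ be an odd prime. For characters $\theta$ with values in the $q$-th roots of unity, $\eta^0(\theta)-\eta^0(1)$ defines a homomorphism $\Omega_3(B\Z/q)=H_3(\Z/q)\to\R/\Z$. It is injective, since it takes the value $\pm2/q$ on a lens space.
\end{itemize}
Local densities do not see a flat twist. So the first fact gives
\begin{equation}\label{eq:modZ}
\eta(\chi)-\eta(\chi')\equiv(n_+-n_-)\big(\eta^0(\chi)-\eta^0(\chi')\big)\pmod\Z .
\end{equation}
In particular $\eta$ is locally constant modulo $\Z$, so it varies only by jumps. By our assumption it is constant on the acyclic part of each component of $\mathbf T(M)$. All this holds on every finite cover.

Take an odd prime $q$ not dividing $n_+-n_-$. Let $Y$ be the mapping torus of the automorphism $x\mapsto e^{2\pi i/q}x$ of the compact Riemann surface $y^2=x^q-1$. Its characteristic polynomial on $H_1$ is the $q$-th cyclotomic polynomial, so $H_1(Y)=\Z\oplus\Z/q$. Let $\theta$ be a character of order $q$ that is nontrivial on the torsion. The linking form is nondegenerate, so $\theta$ maps $[Y]$ to a nonzero element of $H_3(\Z/q)$. On the other hand, the $q$-fold cyclic cover of $Y$ along the base is a product, with torsion-free homology. On it, $\theta$ is connected to the trivial character.

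By Liu and Sun \cite{LS}, a closed hyperbolic $3$-manifold has a finite cover with a map of degree one to any given closed oriented $3$-manifold. Take such a map $M'\to Y$, and pull back $\theta$ and the cyclic cover. We get $M''\to M'$, defined by a character $\nu$ of order $q$ in the identity component of $\mathbf T(M')$. For generic $t\in\Un(1)$, and for $\chi=t^\phi$ or $\theta t^\phi$,
\[
\eta_{M''}(\chi)=\sum_{j=0}^{q-1}\eta_{M'}(\chi\nu^j)=q\,\eta_{M'}(\chi).
\]
These two characters lie in the same component of $\mathbf T(M'')$. Hence $\eta_{M'}(\theta t^\phi)=\eta_{M'}(t^\phi)$. This contradicts \eqref{eq:modZ}, whose right hand side has order $q$ in $\R/\Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $V$ be the local system of $\rho$. It has finitely many Galois conjugates $V^\sigma$, say $d$. Passing to a finite cover, we assume that $M$ is fibered and $b_1(M)\geq2$. The closed orbits then have infinitely many directions in homology. We pick nonsingular ones $\gamma_0,\dots,\gamma_d$ that are pairwise linearly independent in $H_1(M;\Q)$.

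\medskip
\emph{Choice of the surface.} For each $j$ take the cover of Proposition~\ref{prop:surface}, with its class $\psi_j$, and a resolving cover of it. Apply Proposition~\ref{prop:sf} to a common cover of all these. For each $\sigma$ we get a further cover $M_\sigma$, and a component of $\mathbf T(M_\sigma)$ that has spectral flow for $V^\sigma$. Call $j$ \emph{good} for $\sigma$ if some circle $\{\chi z^{\psi_j}\mid z\in\Un(1)\}$ in this component has spectral flow.

Of any two indices $j\neq k$, one is good. Indeed, let $\mathcal D_j$ be the set of $\chi$ for which $V^\sigma\otimes\chi$ is not admissible for the $j$-th surface. It is a finite union of level sets of the functions $\chi(g)$, with $g$ covering $\gamma_j$. By linear independence, $\mathcal D_j\cap\mathcal D_k$ has codimension at least two. Take a point $\chi_0$ outside it as in Lemma~\ref{lem:local}, say $\chi_0\notin\mathcal D_j$. By Lemma~\ref{lem:MV}, some $\chi_0z_0^{\psi_j}$ is acyclic. There is a path near $\chi_0$ with nonzero spectral flow whose translate by $z_0^{\psi_j}$ is acyclic. By homotopy invariance, the $\psi_j$-circle through one of its ends has spectral flow.

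Hence some $j$ is good for every $\sigma$. From now on $M$, $S$, $\gamma$, $\psi$ refer to this $j$, and $M_1$ is the chosen resolving cover. Having spectral flow along the $\psi$-circle is an open condition. So there are characters $\chi_\sigma\in\mathbf T(M_\sigma)$ of finite order, and a neighbourhood $\mathcal N$ of $1$ in $\Un(1)$, such that the $\psi$-circle through $\chi_\sigma s^\phi$ has spectral flow for $V^\sigma$ whenever $s\in\mathcal N$.

\medskip
\emph{The coloured automorphism.} Choose $\ell$ so that every translate of $\mathcal N$ contains an $\ell$-th root of unity, and so that $\ell$ has two distinct prime factors larger than $2\phi(\gamma)\dim V$. Let $M_2$ be a resolving cover of $M$ that covers all the $M_\sigma$, and on which all the $\chi_\sigma$ and $\phi\bmod\ell$ are trivial. Put $G=\pi_1(M_1)/\pi_1(M_2)$, and let $\alpha$ run over its irreducible representations. Since $V^\sigma$ is irreducible on $\pi_1(M_2)$, the representations $V^\sigma\otimes\alpha$ of $\pi_1(M_1)$ are irreducible and, for fixed $\sigma$, pairwise nonisomorphic.

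Apply the definition of a resolving cover to these families on $M_1$, and to each $V^\sigma$ on $M_2$. Together with admissibility, this excludes finitely many $t$. Let $\zeta$ be a root of unity none of whose conjugates is excluded. The coloured automorphism $T$ of $V\otimes\zeta^\phi$ on $M_2$ is simple and defined over $\overline\Q$. We check the hypotheses of Theorem~\ref{thm:lg}.

\medskip
\emph{Condition (a).} An embedding in $\C$ turns $V\otimes\zeta^\phi$ into $W=V^\sigma\otimes t^\phi$, with $t$ conjugate to $\zeta$. Choose an $\ell$-th root of unity $\omega$ with $t\omega\in\mathcal N$. The representation of $\pi_1(M_1)$ induced by $\chi_\sigma\omega^\phi$ factors through $G$. Hence, for some $\alpha_0$, the circle $z^\psi$ has spectral flow for $W\otimes\alpha_0$. So does the family of all $\pi_X$ on $M_1$ with $X$ unitary of size $n$, for every $n$.

By Theorem~\ref{thm:HKV}, for large $n$ the hypersurfaces $Z_n(\alpha)$ of the $W\otimes\alpha$ are irreducible and distinct. Their pairwise intersections have real codimension at least two among unitary tuples. By Lemmas~\ref{lem:local} and~\ref{lem:MV}, there is a short path of unitary tuples that has nonzero spectral flow for $W\otimes\alpha_0$ and misses all the other $Z_n(\alpha)$. This path has nonzero spectral flow for $W\otimes\C[G]$. Equivalently, its pullback to $M_2$ has nonzero spectral flow for $W$. The pullback is again a path of local systems $\pi_X$, now indexed by the colours of $M_2$. It cannot be perturbed off the hypersurface $Z_n$ of $T$, and (a) follows.

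\medskip
\emph{Condition (b).} Fix a finite place. The polynomial $\det(1-s^{2\phi(\gamma)}\rho(\gamma)^2)$ in $s$ has integral coefficients and constant term $1$. So it has at most $2\phi(\gamma)\dim V$ roots in the residue field. The $\ell$-th roots of unity have more residues than that. Hence, for one of them, $V\otimes(\zeta\omega)^\phi$ is admissible on $M$ over the valuation ring. By \eqref{eq:handle} its return map is an automorphism of a lattice in $H_1(S;V\otimes(\zeta\omega)^\phi)$, so its eigenvalues are units. As $\omega^\phi$ is trivial on $M_2$, they are also eigenvalues of $T$.

\medskip
\emph{Conclusion.} By Theorem~\ref{thm:lg} and Lemma~\ref{lem:MV}, there is a tuple $X$ of permutation matrices with $H^1(M_2;V\otimes\zeta^\phi\otimes\pi_X)\neq0$. Thus $H^1(M_2;V\otimes\beta_\zeta)\neq0$ for some irreducible summand $\beta_\zeta$ of $\zeta^\phi\otimes\pi_X$, and $\beta_\zeta$ has finite image.

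Fix a lift $g$ of $\gamma$ to $M_2$. It misses the surface, so it acts on $\beta_\zeta$ by the scalar $\zeta^{\phi(g)}$. As $\zeta$ varies, we therefore obtain infinitely many nonisomorphic $\beta_\zeta$. By Shapiro's lemma, $\dim H^1(M';V)\geq k$ on any finite cover $M'$ of $M_2$ that trivializes $k$ of them.\qed

\begin{rem}
The theorem fails without integrality, and also if the hermitian form is required at only one place. Consider a character $\lambda^\phi$ of a fibered manifold, with $|\lambda|=1$. If it has cohomology on a finite cover, then $\lambda$ is an algebraic integer whose conjugates are bounded by the dilatation of the monodromy. This excludes $(3+4i)/5$, as well as the unimodular conjugates of a large Salem number.
\end{rem}

\section{The holonomy and infinitesimal rigidity}\label{sec:appl}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
After passing to a finite cover and conjugating, a lift $\rho$ of the holonomy takes values in $\SL(2,\overline\Z)$ and has traces in $k$, see \cite{MR}. So $V_n\otimes\overline V_n$ is defined over $\overline\Z$. It is strongly irreducible by the Borel density theorem.

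The field $k$ is not real, so complex conjugation induces its nontrivial automorphism $\iota$ over the totally real subfield. The conjugate of $V_n\otimes\overline V_n$ by $\sigma$ is $\operatorname{Sym}^{n-1}\rho_1\otimes\operatorname{Sym}^{n-1}\rho_2$, where $\rho_1$ and $\rho_2$ have traces $\sigma(\operatorname{tr}\rho)$ and $\sigma\iota(\operatorname{tr}\rho)$.

Suppose that $\sigma(k)$ is not real. Then $\rho_2\cong\overline{\rho_1}$, and the representation is again a pullback of $V_n\otimes\overline V_n$. This is the complexification of the space of hermitian $n\times n$ matrices. Let $J$ be the matrix of the invariant bilinear form on $V_n$, chosen real and orthogonal. The quadratic form $\operatorname{tr}(AJ\overline AJ^{-1})$ on hermitian matrices is invariant. Its signature is the trace of the involution $A\mapsto J\overline AJ^{-1}$, which is $\pm n$.

Suppose now that $\sigma(k)$ is real. Then each $\rho_i$ is conjugate into $\operatorname{SU}(2)$ or $\operatorname{SU}(1,1)$, according to whether or not the quaternion algebra ramifies at the corresponding place. So the tensor product preserves a nondegenerate hermitian form. If $n$ is odd, its signature is odd. If both places ramify, the form is definite.

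Theorem~\ref{thm:main} therefore applies in the stated cases. The last assertion follows because every irreducible representation of the real group $\SL(2,\C)$ is some $V_m\otimes\overline V_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
The representation $\operatorname{Ad}\circ\rho$ is defined over $\Z$, so it is its only Galois conjugate. It is strongly irreducible, because $\rho$ is Zariski dense in a connected simple group. It preserves the Killing form, whose signature on a split real Lie algebra equals the rank. We conclude by Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{A lemma on lattices}\label{app}

As in \cite{EH}, we first construct an approximate solution and then correct it. Here the approximate solution is a discrete Gaussian, and the correction moves its error into a fixed finite set.

\begin{lemma}\label{lem:round}
Let $\Lambda$ be a lattice in a euclidean space $E=E_1\oplus\dots\oplus E_r$, with projections $p_i$, and let $T$ be an automorphism of $E$. Assume that $T$ and the $p_i$ are rational with respect to $\Lambda$, and that no eigenvalue of $T$ is a root of unity. Assume also that, for each $i$, the maps $p_i,p_iT\colon E\to E_i$ send $\Lambda$ onto the same lattice $\Lambda_i$ and induce the same quotient norm. Then there is a finite list of points of $\Lambda$, not all zero, whose images under $p_i$ and $p_iT$ agree up to permutation for every $i$.
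\end{lemma}

\begin{proof}
Define a map between spaces of finitely supported measures,
\[
\partial\colon\R[\Lambda]\to\bigoplus_i\R[\Lambda_i],\qquad\partial[w]=\sum_i\big([p_iw]-[p_iTw]\big).
\]
It suffices to find $\mu\geq0$, not supported at the origin, with $\partial\mu=0$. Indeed the equations are rational, so $\mu$ can then be taken integral.

Call $p_i$ and $p_iT$ \emph{partners}, and let $k,l$ denote maps among these $2r$. The right inverse $l^+$ of minimal norm is an isometric embedding. For $u\in\Lambda_i$ there is $w\in\Lambda$, at bounded distance from $l^+u$, with $lw=u$. So a term $\pm[u]$ can be cancelled by adding $\partial[w]$, where $l$ is $p_iT$ or $p_i$ according to the sign. This creates $2r-1$ new terms, at the points $kw$ with $k\neq l$. We cancel these in the same way. After $m$ generations, the remaining terms are at distance $O(m)$ from points
\begin{equation}\label{eq:contract}
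k_ml_m^+\cdots k_1l_1^+u,
\end{equation}
where $k_j\neq l_j$ and $l_{j+1}$ is the partner of $k_j$.

We claim that, for some $m$, all the operators in \eqref{eq:contract} have norm less than $1$. Each $kl^+$ has norm at most $1$. It preserves the norm of $u$ exactly when the functional $l^*\langle u,\cdot\rangle$ factors through $k$, and then this functional equals $k^*\langle kl^+u,\cdot\rangle$. So the vectors whose norm is preserved by \eqref{eq:contract} correspond to a rational subspace of $E_i^*$. If the claim fails, K\"onig's lemma gives an infinite sequence $(l_j,k_j)$ and nonzero functionals $\lambda_j$ with $l_j^*\lambda_j=k_j^*\lambda_{j+1}$, where $\lambda_1$ can be taken integral. By the hypotheses on the lattices and norms, all the functionals $f_j=l_j^*\lambda_j$ are integral and have the same norm. The images of the $p_i^*$ are independent, and so are those of the $(p_iT)^*$. Hence exactly one of $l_j,k_j$ involves $T$. It follows that $f_{j+1}=(T^*)^{\pm1}f_j$, with a sign independent of $j$. Thus $T^*$ has a nonzero periodic vector, contrary to the hypothesis.

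By the claim, $m$ generations replace a term at $u$ by boundedly many terms of norm at most $\theta|u|+C$, with $\theta<1$. We iterate this $O(\log|u|)$ times. So there are a finite set $\mathcal B$ and an exponent $\kappa$ with the following property. For every $e\in\bigoplus\R[\Lambda_i]$ there is $\nu\geq0$ such that $e+\partial\nu$ is supported in $\mathcal B$ and
\begin{equation}\label{eq:push}
\|e+\partial\nu\|_1\leq C\sum_u|e(u)|(1+|u|)^\kappa.
\end{equation}

Now let $\mu_R$ give mass $e^{-\pi|w|^2/R^2}$ to each $w\in\Lambda$ with $|w|\leq R^2$. Without the truncation, Poisson summation shows that its image under either $p_i$ or $p_iT$ would give each $u\in\Lambda_i$ the mass
\[
\frac{\operatorname{covol}\Lambda_i}{\operatorname{covol}\Lambda}\,R^{\dim E-\dim E_i}\,e^{-\pi|u|^2/R^2}\big(1+O(e^{-cR^2})\big),
\]
uniformly in $u$, for some $c>0$. The main terms cancel in $\partial\mu_R$, and the truncation costs $O(e^{-cR^2})$ even with polynomial weights. So for $e=\partial\mu_R$ the right hand side of \eqref{eq:push} tends to $0$ as $R\to\infty$.

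We obtain $\nu_R\geq0$ such that $\partial(\mu_R+\nu_R)$ tends to $0$ in the fixed finite dimensional space $\R^{\mathcal B}\cap\operatorname{im}\partial$. Choose a linear right inverse of $\partial$ on this space. It gives signed measures $\nu'_R\to0$, supported in a fixed finite set, with $\partial\nu'_R=\partial(\mu_R+\nu_R)$. Since $\mu_R$ tends to $1$ at every point of $\Lambda$, the measure $\mu_R+\nu_R-\nu'_R$ has the required properties for large $R$.
\end{proof}

\end{document}
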